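\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}\setlist[enumerate]{nosep,label=\textnormal{(\arabic*)}}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bt}[1]{b^{(2)}_{#1}}
\newcommand{\D}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nsg}{\trianglelefteqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\providecommand{\trianglelefteqslant}{\trianglelefteq}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Out}{Out}

\title{Coherent special and RFRS groups in all dimensions}
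\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that three properties of a finitely generated virtually special group are equivalent: coherence, the vanishing of the second $L^2$-Betti number of every subgroup, and being virtually free-by-(free Abelian). For a finitely generated virtually RFRS group of finite rational cohomological dimension, the last property is shown to be equivalent to coherence of the rational group algebra. These results extend the two-dimensional characterisation of Fisher and S\'anchez-Peralta, and prove their conjecture on coherence for finitely generated virtually special groups.

Along the way we prove that free-by-polycyclic groups and their group algebras are coherent, and that every non-trivial finitely generated RFRS group virtually maps onto $\Z$ with kernel the free product of a finitely generated group and a free group. As an application, we classify coherent cubulated hyperbolic groups. They have virtual cohomological dimension at most three.
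\end{abstract}

\maketitle

\section{Introduction}

A group is called \emph{coherent} when each of its finitely generated subgroups has a finite presentation, and a ring is called \emph{coherent} when the same is true of its finitely generated left ideals. Right-angled Artin groups are one of the few classes in which coherence is understood in every dimension: such a group is coherent exactly when its commutator subgroup is free \cite{Droms,SDS}. In this article we show that, up to finite index, the same criterion governs all finitely generated \emph{virtually special} groups, that is, those with a finite-index subgroup embedding in a right-angled Artin group \cite{HW08}. This class contains all finitely generated Coxeter groups \cite{HW10} and all cubulated hyperbolic groups \cite{Agol13}, and it is contained in the class of virtually RFRS groups \cite{Agol08}.

In dimension two, the problem was solved by Fisher and S\'anchez-Peralta \cite[Theorem 1.2 and Corollary 1.6]{FSP}, following work in \cite{FH,JZL,KL,FisherCd}. They proved that for a finitely generated virtually RFRS group $G$ with $\cd_\Q(G)\le2$, coherence is equivalent to $\bt2(G)=0$ and to being virtually free-by-cyclic. In higher dimensions they found necessary conditions. In particular, using a theorem of Fisher \cite[Theorem 5.7]{FisherNov}, they showed that a finitely generated coherent virtually special group is an iterated extension of a free group by cyclic or finite groups \cite[Corollary 1.4]{FSP}. They predicted the converse, and proposed the following.

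\begin{conj}[{\cite[Conjecture 3.9]{FSP}}]\label{conj}
For a virtually locally indicable group $G$, coherence is equivalent to each of the following conditions:
\begin{enumerate}
\item all finitely generated subgroups of $G$ are of type $\FP_\infty(\Q)$;
\item $\bt i(H)=0$ for all $H\le G$ and all $i\ge2$.
\end{enumerate}
\end{conj}

Our main result confirms both predictions for finitely generated virtually special groups. The free kernel of a \emph{free-by-$\Z^r$} group may have any rank, finite or infinite.

\begin{thm}\label{thm:special}
For a finitely generated virtually special group $G$, the following are equivalent:
\begin{enumerate}
\item\label{s:coh} $G$ is coherent;
\item\label{s:alg} $\Q[G]$ is coherent;
\item\label{s:FP2} all finitely generated subgroups of $G$ are of type $\FP_2(\Q)$;
\item\label{s:FP} all finitely generated subgroups of $G$ are of type $\FP_\infty(\Q)$;
\item\label{s:b2} $\bt2(H)=0$ for all $H\le G$;
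\item\label{s:bi} $\bt i(H)=0$ for all $H\le G$ and all $i\ge2$;
\item\label{s:fba} $G$ is virtually free-by-$\Z^r$ for some $r\ge0$;
\item\label{s:it} $G$ is an iterated extension of a free group by cyclic or finite groups.
\end{enumerate}
\end{thm}

Neither Theorem~\ref{thm:special} nor Conjecture~\ref{conj} holds verbatim for all RFRS groups, since $\Z\wr\Z$ is RFRS, satisfies \ref{s:bi}, and is incoherent \cite[Example 3.11]{FSP}. For RFRS groups of finite dimension we prove the following.

\begin{thm}\label{thm:RFRS}
Let $n\ge2$ and let $G$ be a finitely generated virtually RFRS group with $\cd_\Q(G)\le n$. The following are equivalent, and they imply that $G$ is coherent:
\begin{enumerate}
\item\label{r:fba} $G$ is virtually free-by-$\Z^r$ for some $r\le n-1$;
\item\label{r:alg} $\Q[G]$ is coherent;
\item\label{r:FP} all finitely generated subgroups of $G$ are of type $\FP_n(\Q)$;
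\item\label{r:bi} $G$ is of type $\FP_{n-1}(\Q)$, and $\bt i(H)=0$ for all $H\le G$ and all $i\ge2$;
\item\label{r:wd} $G$ is of type $\FP_{n-1}(\Q)$, and the algebra $\mathcal U(G)$ of affiliated operators has weak dimension at most one over $\Q[G]$.
\end{enumerate}
\end{thm}

Vanishing of the top $L^2$-Betti number passes to subgroups, so the case $n=2$ recovers the characterisation of Fisher and S\'anchez-Peralta. For larger $n$ one has to consider subgroups, as the $L^2$-acyclic incoherent group $F_2\times F_2\times\Z$ shows. The bound on $r$ is optimal, because a free-by-$\Z^r$ group has dimension at most $r+1$.

Fisher conjectured that for RFRS groups of type $\FP$, coherence of $G$, coherence of $\Q[G]$, and the weak dimension condition in \ref{r:wd} are equivalent \cite[Conjecture 1.4]{FisherNov}. It is shown in \cite{FSP} that the second property implies the third. By Theorem~\ref{thm:RFRS}, the third implies the other two. We do not prove the remaining implication, from coherence of $G$, for groups of dimension at least three that are not virtually special. A counterexample would be a coherent group with a finitely generated subgroup that is not of type $\FP_\infty(\Q)$. We do, however, remove the dimension hypothesis from the obstruction to coherence in \cite[Theorem 1.2]{FSP}.

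\begin{thm}\label{thm:obstruction}
Let $G$ be a virtually RFRS group and let $i\ge2$. If $\bt i(G)>0$, then $G$ has a finitely generated subgroup $A$ with $\bt i(A)=\infty$. In particular, every coherent virtually RFRS group has vanishing second $L^2$-Betti number.
\end{thm}

The subgroup $A$ is not of type $\FP_i(\Q)$. By comparison, \cite[Theorem 3.5]{FSP} gives a finitely generated subgroup that is not of type $\FP_{i+1}(\Q)$, which does not witness incoherence.

\subsection{An application to hyperbolic groups}

Wise asks whether a coherent torsion-free hyperbolic group can have cohomological dimension four or more \cite[Problem 28]{Wise}. We answer this in the cubulated case.

\begin{cor}\label{cor:hyp}
An infinite cubulated hyperbolic group is coherent if and only if it has a finite-index subgroup of the form
\[
(\Sigma_1*\cdots*\Sigma_p*F)\rtimes\Z,
\]
where $p\ge0$, the $\Sigma_j$ are closed hyperbolic surface groups, and $F$ is free. In particular, cubulated hyperbolic groups of virtual cohomological dimension at least four are incoherent.
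\end{cor}

Linton obtained such a decomposition, allowing infinitely many surface factors, under the stronger assumption that all finitely generated subgroups are hyperbolic \cite[Theorem A.1]{FSP}. For coherent groups his result was conditional \cite[Proposition A.9]{FSP}.

\subsection{Virtual characters and polycyclic extensions}

The proofs rest on two general theorems. The first provides the sufficient condition for coherence.

\begin{thm}\label{thm:poly}
If $G$ is virtually free-by-polycyclic, then $G$ is coherent and $k[G]$ is coherent for every field $k$.
\end{thm}

For free-by-cyclic groups, this is due to Feighn--Handel \cite{FH} and Henneke--L\'opez-\'Alvarez \cite{HLA}; see also \cite{JZL,FSPtop} for results in dimension two. The homological method of Jaikin-Zapirain and Linton \cite{JZL} uses the projectivity of the relation module, which fails in higher dimensions. We replace it by a version of Hilbert's basis theorem.

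The second theorem extends Kielak's virtual fibring theorem \cite{Kielak} to groups whose first $L^2$-Betti number need not vanish.

\begin{thm}\label{thm:kernel}
Every non-trivial finitely generated RFRS group has a finite-index subgroup of the form $(A*F)\rtimes\Z$, where $A$ is finitely generated and $F$ is free.
\end{thm}

We prove it by splicing together chain homotopies defined over two opposite Novikov rings. The use of opposite completions is familiar from the work of Sikorav and Ranicki \cite{Ranicki}, and is central to \cite{FisherCd,FisherNov,FSP}. Iterating the argument shows that a finitely generated RFRS group which is not virtually free-by-(free Abelian) contains, for every $r$, an extension of a finitely generated one-ended group by $\Z^r$. Theorems~\ref{thm:special} and~\ref{thm:RFRS} are then proved by bounding $r$.

\subsection*{Organisation of the paper}

Section~\ref{sec:prelims} collects the results we quote. Theorems~\ref{thm:kernel} and~\ref{thm:obstruction} are proved in Section~\ref{sec:kernels}, and Theorem~\ref{thm:poly} in Section~\ref{sec:poly}. Section~\ref{sec:raag} bounds $r$ for subgroups of right-angled Artin groups. In Section~\ref{sec:apps} we deduce Theorems~\ref{thm:special} and~\ref{thm:RFRS} and Corollary~\ref{cor:hyp}.

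\section{Preliminaries}\label{sec:prelims}

Modules are left modules unless we say otherwise, and groups are countable whenever $L^2$-invariants are involved. We write $I_G$ for the augmentation ideal of $\Q[G]$.

\subsection{Finiteness properties and splittings}

\begin{thm}\label{thm:classical}
Let $G$ be a group.
\begin{enumerate}
\item\label{c:BE} \textup{(Bieri--Eckmann \cite[Theorem 1.3]{Bieri})} $G$ is of type $\FP_m(\Q)$ if and only if $\varinjlim\HH^i(G;W_\lambda)=0$ for all $i\le m$ and all direct systems of $\Q[G]$-modules with $\varinjlim W_\lambda=0$.
\item\label{c:Fel} \textup{(Fel'dman \cite[Theorem 5.5]{Bieri})} If $E\nsg G$ is of type $\FP(\Q)$ and $G/E\cong\Z^r$, then $\cd_\Q(G)=\cd_\Q(E)+r$.
\item\label{c:BS} \textup{(Bieri--Strebel \cite[Theorem A]{BS})} If $G$ is of type $\FP_2(\Q)$ and $G/N\cong\Z$, then $G$ is an HNN extension whose base and associated subgroups are finitely generated subgroups of $N$.
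\item\label{c:Dun} \textup{(Dunwoody \cite{Dunwoody})} If $G$ is torsion-free and $\cd_\Q(G)\le1$, then $G$ is free.
\item\label{c:DD} \textup{(Dicks--Dunwoody \cite[Theorem III.8.5]{DD})} Let $d\colon G\to P$ be a derivation into a free $\Q[G]$-module. Then $P$, with the action $g\cdot p=gp+d(g)$, is the vertex set of a $G$-tree with finite edge stabilisers.
\end{enumerate}
\end{thm}

Item \ref{c:DD} is the Almost Stability Theorem. To put it in this form, view $P$ as the module of finitely supported functions from $G$ to a vector space $V$. Since $\HH^1(G;V^G)=0$, we have $d(g)=gv-v$ for some $v\in V^G$, and $p\mapsto v+p$ identifies $P$ with the $G$-stable almost equality class of $v$.

The next observation will be used twice, once with left and right exchanged.

\begin{lem}\label{lem:tor}
Let $X$ be a right $R$-module of projective dimension at most one. If $M$ embeds in a product of modules $M_j$ with $\Tor_1^R(X,M_j)=0$, then $\Tor_1^R(X,M)=0$.
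\end{lem}
\begin{proof}
Take a projective resolution $0\to P_1\to P_0\to X\to0$, with $P_1$ a summand of $\bigoplus_JR$. It exhibits $\Tor_1^R(X,-)$ as a subfunctor of $M\mapsto\bigoplus_JM$. A non-zero element of $\bigoplus_JM$ has non-zero image in $\bigoplus_JM_j$ for some $j$.
\end{proof}

\subsection{\texorpdfstring{$L^2$}{L2}-Betti numbers}\label{subsec:L2}

We refer to \cite{Luck} for background. The vanishing of $\bt i$ is a commensurability invariant, and $\bt i(G)$ is finite when $G$ is of type $\FP_i(\Q)$. A group is \emph{$L^2$-acyclic} if $\bt i$ vanishes for all $i\ge0$. Thus the trivial group is not $L^2$-acyclic.

Let $G$ be locally indicable. The division closure $\D_G$ of $\Q[G]$ in $\mathcal U(G)$ is a division ring \cite{JZLA}, and it has the following standard properties (see \cite[Chapter 10]{Luck} and \cite[Section 3]{OS}).
\begin{itemize}
\item For $H\le G$ we have $\D_H\subseteq\D_G$ and $\bt i(H)=\dim_{\D_G}\HH_i(H;\D_G)$.
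\item The multiplication map $\D_H\otimes_{\Q[H]}\Q[G]\to\D_G$ is injective, and it is bijective when $H$ has finite index.
\item For $N\nsg G$, the image of this map is a crossed product $\D_N*(G/N)$. By Shapiro's lemma, $\HH_i(G;\D_N*(G/N))\cong\HH_i(N;\D_N)$.
\item If $G/N\cong\Z^r$, then $\D_G$ is the Ore localisation of $\D_N*(G/N)$, and so is flat over it.
\end{itemize}
They give the following well-known form of L\"uck's mapping torus theorem.

\begin{lem}\label{lem:torus}
If $G$ is locally indicable, $G/N\cong\Z$, and $\bt i(N)<\infty$, then $\bt i(G)=0$.
\end{lem}
\begin{proof}
The $\D_N*\Z$-module $\HH_i(G;\D_N*\Z)$ is finite-dimensional over $\D_N$. It is therefore torsion, and its Ore localisation $\HH_i(G;\D_G)$ vanishes.
\end{proof}

\subsection{RFRS groups and Novikov rings}\label{subsec:Nov}

A group $G$ is \emph{RFRS} if it has a descending chain of finite-index normal subgroups $G_j$, starting at $G$ and with trivial intersection, such that $G_{j+1}$ contains the kernel of $G_j\to\HH_1(G_j;\Q)$ for every $j$. RFRS groups are locally indicable, and their subgroups are RFRS.

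A \emph{virtual character} of $G$ is a homomorphism $\chi\colon H\to\Z$ defined on a subgroup of finite index. Its \emph{Novikov ring} $\widehat{\Q[H]}^\chi$ consists of the formal series on $H$, with rational coefficients, that have finitely many terms in $\chi^{-1}((-\infty,c])$ for each $c$. We need Kielak's theorem only for complexes with two terms.

\begin{thm}[{\cite[Theorem 5.2]{Kielak}}]\label{thm:Kielak}
Let $G$ be a finitely generated RFRS group, and let $T$ be a $d\times d$ matrix over $\Q[G]$ that is invertible over $\D_G$. There is a virtual character $\chi\colon H\to\Z$ such that, for both signs, right multiplication by $T$ is bijective on
\[
\Big(\widehat{\Q[H]}^{\pm\chi}\otimes_{\Q[H]}\Q[G]\Big)^d.
\]
\end{thm}

We will apply this to subgroups $L\le G$ that need not be finitely generated. Suppose that $\chi$ is non-zero on $L'=L\cap H$, and write $L'=N\rtimes\langle t\rangle$ with $N=L\cap\ker\chi$ and $\chi(t)>0$. The two Novikov rings of $L'$ are the skew Laurent series rings
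\[
\mathcal R^+=\Q[N]((t)),\qquad \mathcal R^-=\Q[N]((t^{-1})).
\]
They lie in the division rings $\mathcal E^+=\D_N((t))$ and $\mathcal E^-=\D_N((t^{-1}))$, each of which also contains the Ore localisation $\D_{L'}$ of $\D_N*\Z$.

For a free $\Q[L]$-module $C$, put
\[
\D C=\D_L\otimes_{\Q[L]}C=\D_{L'}\otimes_{\Q[L']}C,\qquad C^\pm=\mathcal R^\pm\otimes_{\Q[L']}C.
\]
Both embed in $\mathcal E^\pm\otimes_{\Q[L']}C$. A $\D_L$-linear map $s\colon\D C\to\D B$ extends uniquely to an $\mathcal E^\pm$-linear map $s^\pm$ between these larger modules. We call $s$ \emph{$\chi$-admissible} if $s^\pm(C^\pm)\subseteq B^\pm$ for both signs.

\begin{lem}\label{lem:admissible}
Let $L$ be a non-trivial subgroup of a finitely generated RFRS group $G$. Suppose we are given finitely many $\D_L$-linear maps $\D C\to\D B$, where the modules $B$ and $C$ are finitely generated and free over $\Q[L]$. Then there is a virtual character $\chi\colon H\to\Z$ of $G$, non-zero on $L\cap H$, for which all these maps are $\chi$-admissible.
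\end{lem}
\begin{proof}
Since $\Q[L]$ generates $\D_L$ as a division ring, every matrix over $\D_L$ has the form $aT^{-1}b$, where $a$, $T$, $b$ are matrices over $\Q[L]$ and $T$ is invertible over $\D_L$ \cite[Section 7.1]{Cohn}. Write the given maps in this way. Apply Theorem~\ref{thm:Kielak} to the block sum of the resulting matrices $T$ and the $1\times1$ matrix $1-g$, where $1\ne g\in L$.

View $\widehat{\Q[H]}^{\pm\chi}\otimes_{\Q[H]}\Q[G]$ as a set of formal series on $G$. As a right $\Q[L]$-module, it is the direct sum of the series supported on $L$ and those supported off $L$. The first summand is $\widehat{\Q[L']}^{\pm\chi}\otimes_{\Q[L']}\Q[L]$, so every block acts bijectively on the appropriate power of this module. If $\chi$ vanished on $L'$, this module would be $\Q[L]$, on which $1-g$ does not act surjectively. Hence $\chi(L')\ne0$. Each $T^{-1}$ is now $\chi$-admissible, and so is each $aT^{-1}b$.
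\end{proof}

\section{Kernels of virtual characters}\label{sec:kernels}

Call a module $X$ \emph{nearly free} if it has a finitely generated submodule $X_0$ such that the quotient map $X\to X/X_0$ factors through a free module. Adding a free summand preserves this property. So does passing to a direct summand $Y$: if $p\colon X\to Y$ is the projection, then $Y\to Y/p(X_0)$ factors through $X\to X/X_0$.

\begin{lem}\label{lem:nearly}
Let $N$ be a torsion-free group. If $I_N$ is nearly free, then $N=A*F$ with $A$ finitely generated and $F$ free.
\end{lem}
\begin{proof}
After enlarging $X_0$, we may take it to be $\Q[N]I_B$ for a finitely generated subgroup $B\le N$. Then $I_N/X_0$ is the kernel $J$ of the augmentation $\Q[N/B]\to\Q$. So there are a free module $P$, a derivation $d\colon N\to P$, and a homomorphism $\rho\colon P\to J$ with $\rho(d(g))=gB-B$. By Theorem~\ref{thm:classical}\ref{c:DD}, $N$ acts on a tree with vertex set $P$ and trivial edge stabilisers.

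The map $v\mapsto B+\rho(v)$ from the vertex set to $\Q[N/B]$ is equivariant, and its values have augmentation $1$. Hence each vertex stabiliser $N_v$ preserves a non-empty finite subset of $N/B$. After translating $v$, we may assume that this subset contains the coset $B$. Then $B_v=B\cap N_v$ has finite index in $N_v$. As $N$ is torsion-free, $B_v\ne1$ whenever $N_v\ne1$.

By Grushko's theorem, the groups $B_v$ are finitely generated, and they are non-trivial for only finitely many $B$-orbits of vertices. It follows that the groups $N_v$ are finitely generated, and non-trivial for only finitely many $N$-orbits. Bass--Serre theory gives the decomposition.
\end{proof}

The next proposition is the main step. Its hypothesis on Betti numbers is empty when $m=1$, and the case $m=1$, $L=A=G$ is Theorem~\ref{thm:kernel}. For $m>1$ it should be compared with Fisher's higher fibring theorem \cite{FisherImp}.

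\begin{prop}\label{prop:step}
Let $G$ be a finitely generated RFRS group and let $m\ge1$. Let $L=A*F$ be a non-trivial subgroup of $G$, where $F$ is free, $A$ is of type $\FP_m(\Q)$, and $\bt i(A)=0$ for $2\le i\le m$. Then there is a virtual character $\chi\colon H\to\Z$ of $G$, non-zero on $L\cap H$, such that
\[
L\cap\ker\chi=A'*F'
\]
with $A'$ of type $\FP_m(\Q)$ and $F'$ free.
\end{prop}
\begin{proof}
The module $I_L$ is the direct sum of $M=\Q[L]\otimes_{\Q[A]}I_A$ and a free module. Choose a free resolution $(C_\bullet,\partial)$ of $M$ with $C_i$ finitely generated for $i<m$. For $1\le i<m$ we have $\HH_i(\D C_\bullet)\cong\HH_{i+1}(A;\D_L)=0$. Since $\D C_{m-1}$ is finite-dimensional, $C_m$ has a finitely generated free summand $C_m'$ with $\partial(\D C_m')=\partial(\D C_m)$. By linear algebra there are $\D_L$-linear maps $s_i\colon\D C_i\to\D C_{i+1}$ for $0\le i<m$, with $s_{m-1}$ taking values in $\D C_m'$, such that
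\begin{equation}\label{eq:homotopy}
\partial s_0z=z\quad(z\in\partial C_1),\qquad \partial s_i+s_{i-1}\partial=1\quad(1\le i<m).
\end{equation}
Use Lemma~\ref{lem:admissible} to choose $\chi$ so that all the $s_i$ are $\chi$-admissible, and keep the notation $L'$, $N$, $t$ of Section~\ref{subsec:Nov}. The identities \eqref{eq:homotopy} persist over $\mathcal E^\pm$, so they hold for the maps $s_i^\pm\colon C_i^\pm\to C_{i+1}^\pm$.

Fix $\Q[L']$-bases of $C_0,\dots,C_{m-1},C_m'$, and grade these modules by the exponent of $t$. Each graded piece is a finitely generated free $\Q[N]$-module, and $\partial$ changes degrees by at most some constant $c$. Let $S_i\subseteq C_i$ be the sum of the pieces with degree in $[-c,c]$. Degrees are bounded below in an element of $C_i^+$, and bounded above in an element of $C_i^-$. Truncation therefore defines $\Q[N]$-linear maps
\[
\sigma_i\colon C_i\to C_{i+1},\qquad \sigma_i(x)=(s_i^+x)_{<0}+(s_i^-x)_{\ge0}.
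\]
In degrees below $-c$, the elements $\partial\sigma_ix$ and $\sigma_{i-1}\partial x$ agree with $\partial s_i^+x$ and $s_{i-1}^+\partial x$. In degrees above $c$, they agree with $\partial s_i^-x$ and $s_{i-1}^-\partial x$. So \eqref{eq:homotopy} gives
\begin{align}
(1-\partial\sigma_0)(\partial C_1)&\subseteq S_0,\label{eq:zero}\\
(1-\partial\sigma_i-\sigma_{i-1}\partial)(C_i)&\subseteq S_i\qquad(1\le i<m).\label{eq:higher}
\end{align}

Let $M_0$ be the image of $S_0$ in $M$. By \eqref{eq:zero}, the map $1-\partial\sigma_0$ induces a map from $M=C_0/\partial C_1$ to the free $\Q[N]$-module $C_0/S_0$. Its composition with $C_0/S_0\to M/M_0$ is the quotient map. Thus $M$, and hence $I_L$, is nearly free over $\Q[N]$. Now $I_N$ is a direct summand of $I_L$, because $I_L/I_N\cong\Q[L]/\Q[N]$ is free over $\Q[N]$. By Lemma~\ref{lem:nearly}, $N=A'*F'$ with $A'$ finitely generated and $F'$ free.

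Finally, let $(W_\lambda)$ be a direct system of $\Q[N]$-modules with zero limit, and let $1\le i<m$. By \eqref{eq:higher}, a $\Q[N]$-linear cocycle $f\colon C_i\to W_\lambda$ is cohomologous to one with values in the finitely generated module $f(S_i)$, and this module maps to zero in some $W_\mu$. Hence $\varinjlim\Ext^i_{\Q[N]}(M,W_\lambda)=0$. The functor $\HH^{i+1}(N;-)=\Ext^i_{\Q[N]}(I_N,-)$ is a summand of $\Ext^i_{\Q[N]}(M,-)$, so
\[
\varinjlim\HH^j(N;W_\lambda)=0\qquad(2\le j\le m).
\]
This property passes to the retract $A'$ of $N$. It also holds for $A'$ in degrees $j\le1$, by finite generation. Theorem~\ref{thm:classical}\ref{c:BE} shows that $A'$ is of type $\FP_m(\Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
We may assume that $G$ is RFRS. Since $\HH_i(G;\D_G)$ is the direct limit of the groups $\HH_i(G_0;\D_G)$ over the finitely generated subgroups $G_0$, we may also assume that $G$ is finitely generated. By Theorem~\ref{thm:kernel} it is virtually $(A*F)\rtimes\Z$ with $A$ finitely generated. Lemma~\ref{lem:torus} gives $\bt i(A*F)=\infty$, and $\bt i(A*F)=\bt i(A)$ because $i\ge2$.
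\end{proof}

The character in Proposition~\ref{prop:step} is defined on a finite-index subgroup of the ambient group. Iterating therefore produces maps to free Abelian groups, and not merely a subnormal series.

\begin{thm}\label{thm:structure}
Let $m\ge1$ and $r\ge0$. Let $G$ be a RFRS group of type $\FP_m(\Q)$ such that $\bt i(A)=0$ for all $A\le G$ and all $2\le i\le m$. There are a finite-index subgroup $H\le G$ and an epimorphism $\varphi\colon H\to\Z^s$, with $s\le r$, such that:
\begin{enumerate}
\item\label{t:rank} $s=r$ unless $\ker\varphi=1$;
\item\label{t:dec} $\ker\varphi=E_1*\cdots*E_p*F$, where $p\ge0$, $F$ is free, and each $E_j$ is one-ended and of type $\FP_m(\Q)$;
\item\label{t:norm} the normaliser $K_j$ of $E_j$ in $H$ satisfies $K_j/E_j\cong\Z^r$.
\end{enumerate}
\end{thm}
\begin{proof}
We first find $\varphi$ satisfying \ref{t:rank} with kernel $L=A*F$, where $A$ is of type $\FP_m(\Q)$ and $F$ is free. For $r=0$, take $H=G$. Suppose $\varphi$ has been found for $r$. If $L=1$, it also works for $r+1$. Otherwise, Proposition~\ref{prop:step} applied to $L\le H$ gives $\chi\colon H'\to\Z$, non-zero on $L\cap H'$. The map $(\varphi,\chi)\colon H'\to\Z^{r+1}$ has image of rank $r+1$, and its kernel $L\cap\ker\chi$ has the required form.

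The Grushko decomposition of $A$ now gives \ref{t:dec}. Indeed, its non-cyclic factors are one-ended by Stallings' theorem, and they are of type $\FP_m(\Q)$ because they are retracts of $A$.

By Kurosh's theorem, the $L$-conjugates of the $E_j$ are exactly the maximal non-cyclic freely indecomposable subgroups of $L$. So $H$ permutes their finitely many $L$-conjugacy classes, and $K_jL$ has finite index in $H$. A non-trivial free factor is its own normaliser, so $K_j\cap L=E_j$. Hence $K_j/E_j\cong K_jL/L\cong\Z^r$.
\end{proof}

\section{Coherence of free-by-polycyclic groups}\label{sec:poly}

Let $R$ be a ring. Let $\cC$ be a class of $R$-modules that contains $R$ and is closed under isomorphisms, submodules, direct products, extensions, and direct limits. Call a submodule $L$ of $M\in\cC$ \emph{closed} if $M/L\in\cC$. Intersections and directed unions of closed submodules are closed. In particular, every submodule $V\subseteq M$ has a \emph{closure} $\overline V$.

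We say that $V$ is \emph{dense} if $\overline V=M$. Equivalently, every map from $M$ to a member of $\cC$ that vanishes on $V$ is zero. Since $\cC$ is closed under extensions, $V$ is always dense in $\overline V$.

\begin{defn}
A class $\cC$ as above is \emph{Noetherian} if every $M\in\cC$ with a finitely generated dense submodule is finitely presented.
\end{defn}

A ring with a Noetherian class is coherent, because each finitely generated left ideal lies in $\cC$ and is dense in itself. The point of the definition is that it passes to skew Laurent extensions. This is similar in spirit to the Noetherian hearts of Abramovich and Polishchuk \cite{AP}, although we will not need derived categories.

\begin{lem}\label{lem:stable}
Let $Q_1\to Q_2\to\cdots$ be a sequence of maps in a Noetherian class $\cC$. Suppose that some finitely generated submodule $V\subseteq Q_1$ has dense image in every $Q_j$. Then $Q_j\to Q_{j+1}$ is an isomorphism for all large $j$.
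\end{lem}
\begin{proof}
The limit $Q=\varinjlim Q_j$ lies in $\cC$ and the image of $V$ is dense in it, so $Q$ is finitely presented. Hence, for large $j$, the maps $p_j\colon Q_j\to Q$ have sections $s_j$ compatible with the direct system. Since $V$ is finitely generated, $s_jp_j$ is the identity on the image of $V$ once $j$ is large enough. By density, $s_jp_j=1$. So $p_j$ is an isomorphism for all large $j$.
\end{proof}

\begin{prop}\label{prop:Hilbert}
Let $\tau$ be an automorphism of $R$ and let $S=R[t^{\pm1};\tau]$. Let $\cC$ be a Noetherian class of $R$-modules that is invariant under twisting by $\tau^{\pm1}$. Then the $S$-modules whose restrictions to $R$ lie in $\cC$ form a Noetherian class.
\end{prop}
\begin{proof}
This class inherits the closure properties of $\cC$, and it contains $S$, which is free over $R$. Let $M$ be a member with a dense submodule $SV$, where $V$ is a finitely generated $R$-submodule. For $a\le b$, let $M_{a,b}$ be the $\cC$-closure of $\sum_{j=a}^bt^jV$ in $M$. It is finitely presented over $R$, and $tM_{a,b}=M_{a+1,b+1}$ by invariance of $\cC$. The union of the $M_{a,b}$ is a closed $S$-submodule containing $V$, so it equals $M$.

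The modules $Q_j=M_{0,j}/M_{1,j}$ lie in $\cC$, and $V$ has dense image in each of them. By Lemma~\ref{lem:stable}, there is $l\ge1$ such that the natural map $Q_{j-1}\to Q_j$ is an isomorphism for all $j>l$. Translating by powers of $t$, we obtain
\begin{equation}\label{eq:pushout}
M_{a,b}=M_{a,b-1}+M_{a+1,b},\qquad M_{a,b-1}\cap M_{a+1,b}=M_{a+1,b-1}
\end{equation}
whenever $b-a>l$.

Let $\widetilde M$ be the quotient of $S\otimes_RM_{0,l}$ by the relations $t\otimes x=1\otimes tx$ for $x\in M_{0,l-1}$. It is enough to impose these for $x$ in a finite generating set, so $\widetilde M$ is a finitely presented $S$-module. Consider the $R$-linear maps
\[
f_a\colon M_{a,a+l}\to\widetilde M,\qquad f_a(y)=t^a\otimes t^{-a}y.
\]
The relations say that $f_a$ and $f_{a+1}$ agree on $M_{a+1,a+l}$. By \eqref{eq:pushout} and induction on $b-a$, the maps $f_a$ glue to compatible maps on all $M_{a,b}$ with $b-a\ge l$, and hence to a map $M\to\widetilde M$. This map is inverse to the multiplication map $\widetilde M\to M$. Thus $M$ is finitely presented over $S$.
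\end{proof}

To start the induction, we use Cohn's theory of free ideal rings \cite[Chapters 2 and 7]{Cohn}. Let $F$ be a free group, $k$ a field, and $R=k[F]$. Submodules of free left or right $R$-modules are free. The ring $R$ embeds in a universal division ring of fractions $\D$, to which all automorphisms of $R$ extend. Moreover, a map $R^b\to R^a$ that has rank $q$ over $\D$ factors through $R^q$. The minimisation in the next proof is a linear analogue of the one used by Feighn and Handel \cite{FH}.

\begin{lem}\label{lem:fir}
The $k[F]$-modules $M$ with $\Tor_1^{k[F]}(\D,M)=0$ form a Noetherian class $\cC$, which is invariant under all automorphisms of $k[F]$.
\end{lem}
\begin{proof}
Closure under submodules and products follows from Lemma~\ref{lem:tor}. The other closure properties and the invariance are clear.

A finitely presented module $X$ has a resolution $0\to R^b\to R^a\to X\to0$. We put
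\[
e(X)=a-b=\dim_\D(\D\otimes_RX)-\dim_\D\Tor_1^R(\D,X),
\]
which is additive on short exact sequences. If $X\in\cC$ is finitely generated, then the kernel of a surjection $R^a\to X$ is a free module $P$ for which $\D\otimes_RP$ embeds in $\D^a$. So $X$ is finitely presented and $e(X)\ge0$.

Now let $V$ be a finitely generated dense submodule of $M\in\cC$. Among the finitely generated submodules of $M$ containing $V$, choose $L$ with $e(L)$ minimal. It suffices to show that $M/L\in\cC$, since density then gives $M=L$.

Suppose that $M/L\notin\cC$. Then $L'/L\notin\cC$ for some finitely generated $L'\supseteq L$. This quotient is finitely presented, so there is an exact sequence
\[
0\to R^b\xrightarrow{\ \alpha\ }R^a\to L'/L\to0
\]
in which $\alpha$ has rank less than $b$ over $\D$. Thus $\alpha$ factors through $R^{b-1}$, and its image lies in a free submodule $P\subseteq R^a$ of rank less than $b$. Write $P/\alpha(R^b)=L''/L$. Then $L''$ is finitely generated and $e(L'')=e(L)+e(L''/L)<e(L)$, contradicting the choice of $L$.
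\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Both conclusions pass to finite-index overgroups. So we may assume that there is a series
\[
F=G_0\nsg G_1\nsg\cdots\nsg G_h=G
\]
with infinite cyclic factors, where $F$ is free and normal in $G$. Let $\cC_j$ consist of the $k[G_j]$-modules whose restrictions to $k[F]$ lie in the class of Lemma~\ref{lem:fir}. As $F$ is normal in $G$, the class $\cC_j$ is invariant under conjugation by $G_{j+1}$. By Proposition~\ref{prop:Hilbert} and induction, every $\cC_j$ is Noetherian. Hence $k[G]$ is coherent.

We show that $G$ is coherent by induction on $h$, the case $h=0$ being clear. Let $H\le G$ be finitely generated. We may assume that $H/(H\cap G_{h-1})\cong\Z$. By the first part, $\Q[H]$ is coherent, so $I_H$ is finitely presented and $H$ is of type $\FP_2(\Q)$. As in \cite{JZL}, we now apply Theorem~\ref{thm:classical}\ref{c:BS}. It writes $H$ as an HNN extension of a finitely generated subgroup of $G_{h-1}$ along finitely generated subgroups. The base is finitely presented by induction, and hence so is $H$.
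\end{proof}

\section{Subgroups of right-angled Artin groups}\label{sec:raag}

If the groups $E_j$ of Theorem~\ref{thm:structure} are of type $\FP(\Q)$, then Fel'dman's theorem bounds $r$. Condition \ref{s:b2} of Theorem~\ref{thm:special} comes with no such finiteness assumption, so we need another argument.

We use the following facts about the right-angled Artin group $A_\Gamma$ on a finite graph $\Gamma$. It has finite cohomological dimension, is virtually RFRS \cite{Agol08}, and is residually torsion-free nilpotent \cite{DK}. For each vertex $v$, it is an HNN extension of $A_{\Gamma-v}$ with stable letter $v$. The kernel of the retraction $A_\Gamma\to A_{\Gamma-v}$ acts freely on the Bass--Serre tree, so it is free.

\begin{lem}\label{lem:MV}
Let $G\le A_\Gamma$. If $\bt2(H)=0$ for all $H\le G$, then $\bt i(H)=0$ for all $H\le G$ and all $i\ge2$.
\end{lem}
\begin{proof}
We induct on the number of vertices of $\Gamma$. A subgroup $H\le G$ acts on the Bass--Serre tree above, with vertex and edge stabilisers that embed in $A_{\Gamma-v}$. By induction, their homology with coefficients in $\D_H$ vanishes in degrees at least $2$. The Mayer--Vietoris sequence gives $\HH_i(H;\D_H)=0$ for $i\ge3$.
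\end{proof}

Let $D*Q$ be a crossed product of a division ring and a locally indicable group. A division ring containing $D*Q$ and generated by it is \emph{Hughes-free} if, for every finitely generated subgroup $N\rtimes\langle t\rangle\le Q$ with $t\ne1$, the powers of $t$ are linearly independent over the division subring generated by $D*N$. Hughes proved that any two such division rings are isomorphic over $D*Q$ \cite{Hughes}. The description by series in the next proof is due to Eizenbud and Lichtman \cite{EL}.

\begin{lem}\label{lem:acyclic}
Let $L$ be a locally indicable group and let $P\nsg L$ be such that $L/P$ is free. Let $L=L_0\ge L_1\ge\cdots$ be normal subgroups with intersection $P$ such that each $L/L_j$ is torsion-free nilpotent. If every $L_j$ is $L^2$-acyclic, then so is $P$.
\end{lem}
\begin{proof}
Put $Q=L/P$ and $Q_j=L_j/P$. Consider the subrings $R=\D_P*Q$ and $\Lambda_j=\D_{L_j}*(L/L_j)$ of $\Lambda_0=\D_L$. We claim that
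\begin{equation}\label{eq:intersection}
\bigcap_j\Lambda_j=R.
\end{equation}

Intersecting $Q_j/Q_{j+1}$ with the upper central series of $Q/Q_{j+1}$ refines $(Q_j)$ to a central series with torsion-free factors. So $Q$ has a bi-invariant order in which every $Q_j$ is convex. Let $\mathcal M$ be the Malcev--Neumann division ring of series on $Q$ with coefficients in $\D_P$ and well-ordered support. The division subring of $\mathcal M$ generated by $R$ is Hughes-free, and so is $\D_L$ by Section~\ref{subsec:L2}. We identify the two. Elements of $\D_{L_j}$ are then supported on $Q_j$, so elements of $\Lambda_j$ are supported on finitely many cosets of $Q_j$.

Let $\mathcal M_j\subseteq\mathcal M$ consist of the series whose support meets each coset of $Q_j$ in a finite set. By convexity, $\mathcal M_j$ is the ring of Malcev--Neumann series on $Q/Q_j$ with coefficients in $\D_P*Q_j$. We have $\mathcal M_j\subseteq\mathcal M_{j+1}$. If $0\ne x\in\mathcal M_j$, then the finitely many terms in its leading coset lie in distinct cosets of $Q_l$ for large $l$. The leading coefficient of $x$ in $\mathcal M_l$ is then a monomial, so $x$ is invertible in $\mathcal M_l$. Thus $\bigcup_j\mathcal M_j$ is a division ring, and it contains $\D_L$. An element of $\bigcap_j\Lambda_j$ therefore lies in $\Lambda_l\cap\mathcal M_l$ for some $l$, so its support is finite. This proves \eqref{eq:intersection}.

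Since $Q$ is free, $R$ is left and right hereditary. Let $C_\bullet$ be a free resolution of $\Q$ over $\Q[L]$. Fix $i$ and put
\[
M=\HH_i(R\otimes_{\Q[L]}C_\bullet)\cong\HH_i(P;\D_P).
\]
By hypothesis, each $\Lambda_j\otimes_{\Q[L]}C_\bullet$ is acyclic. The universal coefficient theorem gives $\Lambda_j\otimes_RM=0=\Tor_1^R(\Lambda_j,M)$ for all $j$. The long exact sequences for $\Tor$ now give
\[
\Tor_1^R(\Lambda_0/\Lambda_j,M)=0,\qquad\Tor_1^R(\Lambda_0/R,M)\cong M.
\]
By \eqref{eq:intersection}, $\Lambda_0/R$ embeds in $\prod_j\Lambda_0/\Lambda_j$. So $M=0$ by Lemma~\ref{lem:tor}.
\end{proof}

\begin{prop}\label{prop:nonacyclic}
For every subgroup $E\le A_\Gamma$ there is $U\nsg A_\Gamma$ such that $A_\Gamma/U$ is torsion-free nilpotent and $E\cap U$ is not $L^2$-acyclic.
\end{prop}
\begin{proof}
Killing the vertices one at a time gives normal subgroups
\[
1=P_0\le P_1\le\cdots\le P_s=A_\Gamma
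\]
such that each $P_{i+1}/P_i$ is free and each $A_\Gamma/P_i$ is a right-angled Artin group. We show by induction on $i$ that there is a normal subgroup $U$ with torsion-free nilpotent quotient for which $E\cap U\cap P_i$ is not $L^2$-acyclic. For $i=0$, take $U=A_\Gamma$.

Given $U$ for $i$, choose normal subgroups $A_\Gamma=V_0\ge V_1\ge\cdots$ with torsion-free nilpotent quotients and with intersection $P_i$. Apply Lemma~\ref{lem:acyclic} to
\[
P=E\cap U\cap P_i,\qquad L_j=E\cap U\cap V_j\cap P_{i+1}.
\]
Some $L_j$ is not $L^2$-acyclic, so $U\cap V_j$ works for $i+1$.
\end{proof}

\begin{prop}\label{prop:bound}
Let $K\le A_\Gamma$ be such that $\bt i(H)=0$ for all $H\le K$ and all $i\ge2$. If $E\nsg K$ is finitely generated and $K/E\cong\Z^r$, then $r\le\cd_\Q(K)$.
\end{prop}
\begin{proof}
Take $U$ as in Proposition~\ref{prop:nonacyclic} and put $P=E\cap U$. Then $P\nsg K$, and $E/P$ is finitely generated nilpotent. So $R_0=\D_P*(E/P)$ is Noetherian. The ring $R_r=\D_P*(K/P)$ is obtained from it by a chain $R_0\subset R_1\subset\cdots\subset R_r$ of skew Laurent extensions.

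Exactly one of the groups $\HH_i(P;\D_P)$ is non-zero: the one with $i=0$ if $P=1$, and the one with $i=1$ otherwise. Call it $M$. It is the $R_r$-module $\HH_i(K;R_r)$, and its restriction to $R_0$ is $\HH_i(E;R_0)$. As $E$ is finitely generated, $i\le1$, and $R_0$ is Noetherian, $M$ is finitely generated over $R_0$.

Let $C_\bullet$ be a projective resolution of $\Q$ over $\Q[K]$ of length $n=\cd_\Q(K)$. The only non-zero homology of $R_r\otimes_{\Q[K]}C_\bullet$ is $M$, so $M$ has projective dimension at most $n$ over $R_r$. Since $R_r$ is free over each $R_j$, the module $M$ is of type $\FP$ over $R_j$, of projective dimension $d_j\le n$.

It remains to check that $d_{j+1}>d_j$, for which we follow Fel'dman's argument. Write $R=R_j$, $S=R_{j+1}=R[t^{\pm1};\tau]$, and $d=d_j$. There is an exact sequence
\[
\Ext_R^d(M,S)\xrightarrow{\ 1-\theta\ }\Ext_R^d(M,S)\to\Ext_S^{d+1}(M,S),
\]
where $\theta$ is induced by $f\mapsto tft^{-1}$. Since $M$ is of type $\FP$ over $R$, we have $\Ext_R^d(M,S)=\bigoplus_{l\in\Z}\Ext_R^d(M,Rt^l)$, and $\theta$ maps each summand isomorphically onto the next. So the cokernel of $1-\theta$ is isomorphic to $\Ext_R^d(M,R)$, which is non-zero. Hence $d_{j+1}>d_j$, and $r\le d_r\le n$.
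\end{proof}

\section{Characterisations of coherence and applications}\label{sec:apps}

\subsection{RFRS groups}

We recall that if $\Q[G]$ is coherent, then every finitely generated subgroup $H\le G$ is of type $\FP_\infty(\Q)$. Indeed, the left ideal $\Q[G]I_H\cong\Q[G]\otimes_{\Q[H]}I_H$ is finitely generated and hence of type $\FP_\infty$, and $\Q[G]$ is faithfully flat over $\Q[H]$.

\begin{proof}[Proof of Theorem~\ref{thm:RFRS}]
By Theorem~\ref{thm:poly}, \ref{r:fba} implies \ref{r:alg} and the coherence of $G$. We have just seen that \ref{r:alg} $\Rightarrow$ \ref{r:FP}. If \ref{r:FP} holds, then all finitely generated subgroups are of type $\FP(\Q)$, so all their $L^2$-Betti numbers are finite. Applying Theorem~\ref{thm:obstruction} to each $H\le G$ gives \ref{r:bi}.

Assume \ref{r:bi}. To prove \ref{r:fba}, we may suppose that $G$ is RFRS. Take a projective resolution $C_\bullet$ of $\Q$ of length $n$, with $C_i$ finitely generated for $i<n$. Since $\bt n(G)=0$, the space $\D_G\otimes C_n$ embeds in $\D_G\otimes C_{n-1}$ and is finite-dimensional. As in \cite[Lemma 3.1]{JZL}, this forces $C_n$ to be finitely generated: viewed as a summand of a free module, it involves only finitely many coordinates. Thus $G$ is of type $\FP_n(\Q)$.

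Apply Theorem~\ref{thm:structure} with $m=n$ and $r=n-1$. If $p\ge1$, then $E_1$ is of type $\FP(\Q)$, and Theorem~\ref{thm:classical}\ref{c:Fel} gives
\[
\cd_\Q(E_1)=\cd_\Q(K_1)-(n-1)\le1.
\]
Then $E_1$ is free, by Theorem~\ref{thm:classical}\ref{c:Dun}, which is impossible for a one-ended group. So $p=0$ and \ref{r:fba} holds.

The remaining implications are standard (compare \cite{FisherCd,FisherNov}). Assume \ref{r:fba}, and let $H$ be a finite-index subgroup with $H/F\cong\Z^r$ and $F$ free. The module $\D_F*\Z^r=\D_F\otimes_{\Q[F]}\Q[H]$ has weak dimension at most one over $\Q[H]$, and $\mathcal U(H)$ is flat over $\D_F*\Z^r$. So $\mathcal U(G)=\mathcal U(H)\otimes_{\Q[H]}\Q[G]$ has weak dimension at most one over $\Q[G]$. Together with \ref{r:FP}, this gives \ref{r:wd}. Finally, \ref{r:wd} $\Rightarrow$ \ref{r:bi} because $\bt i(H)$ is the $\mathcal U(G)$-dimension of $\Tor_i^{\Q[G]}(\mathcal U(G),\Q[G/H])$ for every $H\le G$.
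\end{proof}

\subsection{Special groups}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
Let $G_0\le G$ be a finite-index subgroup that is RFRS and embeds in some $A_\Gamma$.

By Theorem~\ref{thm:poly}, \ref{s:fba} implies \ref{s:coh} and \ref{s:alg}. The implications \ref{s:coh} $\Rightarrow$ \ref{s:FP2} and \ref{s:alg} $\Rightarrow$ \ref{s:FP} $\Rightarrow$ \ref{s:FP2} hold for all groups. Theorem~\ref{thm:obstruction} gives \ref{s:FP2} $\Rightarrow$ \ref{s:b2}, and Lemma~\ref{lem:MV}, applied to $G_0$, gives \ref{s:b2} $\Rightarrow$ \ref{s:bi}.

Assume \ref{s:bi}, and apply Theorem~\ref{thm:structure} to $G_0$ with $m=1$ and $r=\cd_\Q(G_0)+1$. If $p\ge1$, then $E_1\nsg K_1$ contradicts Proposition~\ref{prop:bound}. So $\ker\varphi$ is free and \ref{s:fba} holds. The first seven conditions are therefore equivalent.

Passing to a normal core shows that \ref{s:fba} $\Rightarrow$ \ref{s:it}. Conversely, \ref{s:it} is inherited by every subgroup of $G_0$. The second $L^2$-Betti number vanishes for free groups, and its vanishing is preserved by finite extensions and, by Lemma~\ref{lem:torus}, by infinite cyclic ones. So \ref{s:it} $\Rightarrow$ \ref{s:b2}.
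\end{proof}

\subsection{Hyperbolic groups}

\begin{lem}\label{lem:surface}
Let $G$ be a coherent hyperbolic RFRS group. Let $E\nsg K\le G$, where $E$ is finitely generated and one-ended, $\cd_\Q(E)\le2$, and $K/E\cong\Z^r$ with $r\ge1$. Then $E$ is a closed hyperbolic surface group and $r=1$.
\end{lem}
\begin{proof}
The group $E$ is virtually free-by-cyclic by Theorem~\ref{thm:RFRS}, and it has no Baumslag--Solitar subgroups. Mutanguha proved that a finitely generated free-by-cyclic group without such subgroups is hyperbolic \cite{Mut}. So $E$ is hyperbolic.

No element $g\in K\smallsetminus E$ preserves the $E$-conjugacy class of an element $1\ne x\in E$. Otherwise some element of $Eg$ would commute with $x$, giving a copy of $\Z^2$ in $G$. In particular, $\Z^r$ embeds in $\Out(E)$. A torsion-free one-ended hyperbolic group with infinite outer automorphism group splits over $\Z$, by work of Paulin and Rips (see \cite{BF}).

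If $E$ were not a closed surface group, then its canonical JSJ splitting \cite{Bowditch} would be non-trivial, and $K$ would permute the finitely many conjugacy classes of its infinite cyclic edge groups. A finite-index subgroup of $K$ would then fix a non-trivial conjugacy class, which we have excluded. So $E$ is a closed hyperbolic surface group.

After passing to finite-index subgroups of $E$ and $K$, we may assume that the surface is orientable and that $K$ preserves the orientation. Every non-trivial element of $\Z^r$ is pseudo-Anosov, since it has no periodic conjugacy class. An Abelian group of mapping classes containing a pseudo-Anosov element has rank one \cite{BLM}, so $r=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $G$ be an infinite cubulated hyperbolic group. It is virtually special \cite{Agol13}. The group $\Sigma_1*\cdots*\Sigma_p*F$ is free-by-cyclic, since by Kurosh's theorem a map to $\Z$ that is non-zero on each $\Sigma_j$ has free kernel. So the stated condition implies coherence, by Theorem~\ref{thm:special}\ref{s:it}.

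Conversely, suppose that $G$ is coherent. We may assume that it is RFRS. By Theorem~\ref{thm:special}, its finitely generated subgroups are of type $\FP(\Q)$. Put $n=\cd_\Q(G)$.

Suppose that $n\ge4$, and apply Theorem~\ref{thm:structure} with $m=1$ and $r=n-2$. If $p=0$, then $\cd_\Q(G)\le n-1$, which is false. If $p\ge1$, then $\cd_\Q(E_1)\le2$ by Theorem~\ref{thm:classical}\ref{c:Fel}, and Lemma~\ref{lem:surface} gives $r=1$, which is also false. Hence $n\le3$.

Now apply Theorem~\ref{thm:structure} with $m=r=1$. It gives a finite-index subgroup $(E_1*\cdots*E_p*F)\rtimes\Z$. For each $j$ we have $\cd_\Q(E_j)=\cd_\Q(K_j)-1\le2$, so $E_j$ is a closed hyperbolic surface group by Lemma~\ref{lem:surface}. This subgroup has cohomological dimension at most three.
\end{proof}

\end{document}
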